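# One-dimensional Schrödinger maps are globally and unconditionally well-posed in the critical space $H^{1/2}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schrödinger map equation from the line or the circle into $S^2$, or into any Hermitian symmetric space of compact type, is globally well-posed for arbitrarily large data in the scale-invariant space $\dot H^{1/2}$. Uniqueness holds among all weak solutions in $L^\infty_t\dot H^{1/2}_x$. In particular, finite-energy weak solutions are unique and conserve energy, and the vortex filament equation is globally well-posed for closed $H^{3/2}$ curves. For $S^2$, the exponent $1/2$ is sharp on both domains. The proof uses the generalized Hasimoto frame at a scale chosen by the spectral parameter.

## 1. Introduction

Let $\mathfrak g$ be the Lie algebra of a compact connected semisimple group $G$. Let $0\ne A\in\mathfrak g$ satisfy $(\operatorname{ad}A)^3=-\operatorname{ad}A$. The orbits $M=\operatorname{Ad}(G)A$ are the Hermitian symmetric spaces of compact type, with complex structure $\operatorname{ad}p$ at $p\in M$.

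Let $X=\mathbb R$ or $X=\mathbb T=\mathbb R/2\pi\mathbb Z$. The Schrödinger map equation for $u(t):X\to M$ is
$$u_t=\partial_x j(u),\qquad j(u)=[u,u_x].\tag{1.1}$$
For $\mathfrak g=(\mathbb R^3,\times)$ and $M=S^2$, this is the Heisenberg, or Landau–Lifshitz, equation $u_t=u\times u_{xx}$.

Functions on $\mathbb T$ are regarded as periodic functions on $\mathbb R$, and $\|\cdot\|_2$ is the norm of $L^2(X)$. Set
$$\omega_f(h)=\|f(\cdot+h)-f\|_2,\qquad \|f\|_{\dot H^s}^2=\int_0^\infty\frac{\omega_f(h)^2}{h^{1+2s}}\,dh\quad(0<s<1).$$
On the line, the scaling $u(\ell x,\ell^2t)$ preserves $\dot H^{1/2}$. Our phase space is
$$\mathcal H=\{u:X\to M:\ \|u\|_{\dot H^{1/2}}<\infty\},$$
with metric $\|u_1-u_2\|_{\dot H^{1/2}}+\|u_1-u_2\|_{L^2(0,1)}$. No limit at infinity is assumed. For $Q\in M$, let $H^s_Q$ be the set of $M$-valued maps with $u-Q\in H^s(X)$.

A *weak solution* on an interval $J\ni0$ is an $M$-valued $u\in L^\infty_{\rm loc}(J;\dot H^{1/2})$ that satisfies (1.1) in distributions. Section 2.3 explains the meaning of $j(u)$ and $u(0)$.

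### Previous results

Global weak solutions of finite energy, that is, in $L^\infty_t\dot H^1_x$, have been known since the 1980s [SSB]. Global well-posedness is known in $H^2$ [CSU, NSVZ, Mc]; see [RRS] for more general targets. At the $H^1$ level, solutions can be built from the $L^2$ theory of the cubic nonlinear Schrödinger equation (NLS), with uniqueness in a restricted sense [CSU, CET]. Special classes of nondecaying solutions that form corners are treated in [BLTV], which also surveys the Cauchy theory.

For maps $\mathbb T\to S^2$, Jerrard and Smets [JS] proved that a weak solution in the above class stays close, up to translation, to an $H^3$ solution with nearby data. They point out that finite-energy weak solutions "are not known to be unique nor to preserve the energy". They also note the gaps between criticality at $H^{1/2}$, existence at $H^1$, and well-posedness at $H^2$. To my knowledge, well-posedness was not known in any $H^s$ with $s<1$.

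The theory of NLS does not close these gaps. The Hasimoto transform formally sends $H^s$ to $H^{s-1}$. On the line, cubic NLS is well-posed above $H^{-1/2}$ [HKV] but exhibits norm inflation in $H^{-1/2}$ [Ki]. On the circle it is ill-posed below $L^2$ [GO]. The recent $H^{1/2}$ theory of Gérard and Lenzmann [GL] concerns a different equation, half-wave maps, for which the $\dot H^{1/2}$ norm is the conserved energy.

### New results

**Theorem 1.** Let $M$ be a Hermitian symmetric space of compact type, let $X\in\{\mathbb R,\mathbb T\}$, and let $u_0\in\mathcal H$.

**(a)** There is a weak solution $u\in C(\mathbb R;\mathcal H)$ with $u(0)=u_0$.

**(b)** Every weak solution with datum $u_0$, on any interval, coincides with $u$.

**(c)** The map $u_0\mapsto u$ is continuous from $\mathcal H$ to $C(J;\mathcal H)$ for every compact $J$.

**(d)** The quantities $\|u_x(t)\|_2$ and $\|u(t)-Q\|_2$ are conserved when finite. For $0<s<1$, with $C=C(M)$,
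$$\sup_{t\in\mathbb R}\|u(t)\|_{\dot H^s}\le C\exp\big(C\|u_0\|_{\dot H^{1/2}}^2\big)\|u_0\|_{\dot H^s}.$$

**(e)** For $1/2\le s\le1$, the flow is continuous from $\mathbb R\times H^s_Q$ to $H^s_Q$.

**Theorem 2.** Let $M=S^2$, $X\in\{\mathbb R,\mathbb T\}$, $0\le s<1/2$ and $t\ne0$. The time-$t$ map on $H^1_Q$ has no continuous extension $H^s_Q\to H^0_Q$.

The periodic case of Theorem 2 is due to [JS]. We prove the case of the line.

**Corollary 3.** Let $\gamma_0:\mathbb R\to\mathbb R^3$ be an arclength-parametrized curve with $\gamma_0'\in\mathcal H$. The vortex filament equation $\gamma_t=\gamma_x\times\gamma_{xx}$ has exactly one global continuous solution with $\gamma(0)=\gamma_0$ and $\gamma_x\in L^\infty_{\rm loc}(\mathbb R;\mathcal H)$. Closed curves remain closed.

### Method and credits

The starting point is the idea developed by Anco and Asadi [AA], following Hasimoto and [FK, TU]. A parallel frame $g$ writes a map into $M$ as $gAg^{-1}$, and the generalized Hasimoto variable $q=g^{-1}g_x$ is the potential of an isospectral problem.

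We do not apply this to $u$, which is too rough. We keep the Lax pair in the ungauged form of [ZT]. For each spectral parameter $\lambda$, we take the parallel frame of $u$ *smoothed at length $1/|\lambda|$*. Once $u$ oscillates little at that length, the resulting Hasimoto variable is a small perturbation. This gives both the a priori estimate and uniqueness.

Several other ideas have precedents:

- Conserved quantities at imaginary spectral parameter are used in [KVZ, KT].
- Our conserved quantity is a length deficit, in the spirit of [HL, Bi].
- Comparing fundamental solutions by the Phragmén–Lindelöf principle is classical in inverse spectral theory; see [Be].
- Section 8 adapts the Galilean argument of [KPV].

## 2. Preliminaries

In Sections 2–6, constants without subscripts depend only on $M$.

### 2.1. A matrix model

For $p\in M$, the operator $\operatorname{ad}p$ has eigenvalues $i,0,-i$ on $\mathfrak g_{\mathbb C}$. Let $\mathfrak g_p^+$ be its $i$-eigenspace, and let $m=\dim\mathfrak g_p^+$. Through the faithful unitary representation $\Lambda^m\mathfrak g_{\mathbb C}=\mathbb C^N$, we regard $\mathfrak g$ as an algebra of skew-Hermitian matrices. We write $|\cdot|$ for the Hilbert–Schmidt norm, $\|\cdot\|$ for the operator norm, and $\mathbf 1$ for the identity.

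Every $p\in M$ is unitarily conjugate to
$$A=\sum_{\mu\in\Sigma}i\mu P_\mu,\qquad \Sigma\subset\mathbb Z\cap[-m,m],$$
where the $P_\mu$ are the spectral projections of $A$.

The eigenvalue $im$ of $p$ is simple, with eigenline $\Lambda^m\mathfrak g_p^+$. Let $P(p)$ be the orthogonal projection onto this line. The line determines $\mathfrak g_p^+$ and its complex conjugate, hence $\operatorname{ad}p$, hence $p$. So $P$ is injective. It is equivariant, so it has constant rank and is an embedding. By compactness,
$$|p-p'|\le C|P(p)-P(p')|.\tag{2.1}$$
We also have
$$[p,[p,Y]]=-Y\qquad\text{for }Y\in T_pM=[p,\mathfrak g].\tag{2.2}$$

### 2.2. Oscillation at one scale

For $\kappa>0$, define
$$\beta(\kappa;u)=\kappa^2\int_0^{1/\kappa}\omega_u(h)^2dh,\qquad \tau(\kappa;u)=\int_\kappa^\infty\beta(\kappa';u)\frac{d\kappa'}{\kappa'}.$$
Fubini's theorem gives
$$\|u\|_{\dot H^s}^2=(2s+1)\int_0^\infty\kappa^{2s-2}\beta(\kappa;u)\,d\kappa.\tag{2.3}$$
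Plancherel's theorem gives, with sums in place of integrals on $\mathbb T$,
$$\beta\simeq\int_{\xi\ne0}\min(\kappa,\xi^2/\kappa)|\hat u|^2d\xi,\qquad \tau\simeq\int_{\xi\ne0}\min(|\xi|,\xi^2/\kappa)|\hat u|^2d\xi.\tag{2.4}$$
Hence, for $u\in\mathcal H$, we have $\beta\le C\tau\to0$ as $\kappa\to\infty$, and
$$\beta(\kappa;u)\le C(\kappa'/\kappa)\,\beta(\kappa';u)\qquad(\kappa\le\kappa').\tag{2.5}$$

Fix an even smooth probability density $\rho$ supported in $[-1,1]$, and let $\rho_\kappa=\kappa\rho(\kappa\,\cdot)$. Split $u=v+w$ with $v=\rho_\kappa*u$. By (2.4),
$$\kappa\|w\|_2^2+\kappa^{-1}\|v_x\|_2^2\le C\beta,\qquad \|w\|_{\dot H^{1/2}}^2\le C\tau.\tag{2.6}$$

Call $\kappa$ *admissible* if $X=\mathbb R$, or if $X=\mathbb T$ and $\kappa\ge1$. For such $\kappa$, average the inequality $|v(x)-u(y)|\le|w(y)|+\kappa^{-1/2}\|v_x\|_2$ over $y\in[x,x+1/\kappa]$. This gives $\operatorname{dist}(v(x),M)^2\le C\beta$.

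So when $\beta$ is small, the nearest-point projection $p$ of $v$ onto $M$ is smooth, and
$$|u-p|\le2|w|,\qquad |p_x|\le C|v_x|.\tag{2.7}$$
This is the usual Schoen–Uhlenbeck approximation. As $\kappa\to\infty$, we have $p\to u$ in $\mathcal H$. Indeed, $p\to u$ a.e., $|p(x)-p(y)|\le C|v(x)-v(y)|$, and $v\to u$ in $\dot H^{1/2}$, so generalized dominated convergence applies. Thus smooth maps of finite energy are dense in $\mathcal H$.

### 2.3. The current

The space $\mathcal A=H^{1/2}_{\rm loc}\cap L^\infty_{\rm loc}$ is an algebra. Write $f_k\rightharpoonup f$ if $f_k$ is bounded in $\mathcal A$ and converges to $f$ in $L^2_{\rm loc}$. This convergence is stable under products and implies weak convergence in $H^{1/2}_{\rm loc}$.

Let $u,f_1,f_2\in\mathcal A$, with $f_1$ compactly supported. We define $\int f_1j(u)f_2$ by pairing each entry of $u_x\in H^{-1/2}_{\rm loc}$ with the product of the remaining factors.

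Put $I_a=[a-2,a+2]$, and let $\dot H^{1/2}(I_a)$ denote the Gagliardo seminorm on $I_a$. For $\phi$ supported in $[a-1,a+1]$, duality and the algebra property give
$$\Big|\int\phi f_x\Big|\le C\|f\|_{\dot H^{1/2}(I_a)}\|\phi\|_{H^{1/2}},\tag{2.8}$$
$$\Big|\int\phi\, j(u)\Big|\le C\|u\|_{\dot H^{1/2}(I_a)}\big(1+\|u\|_{\dot H^{1/2}}\big)\|\phi\|_{H^1}\qquad(u\in\mathcal H).\tag{2.9}$$
A partition of unity then gives $\|j(u)\|_{H^{-1}(X)}\le C(1+\|u\|^2_{\dot H^{1/2}})$.

If $u_k\to u$ in $\mathcal H$, then $\partial_xu_k$ converges strongly in $H^{-1/2}_{\rm loc}$ and $u_k\rightharpoonup u$. All these pairings therefore converge. By density and (2.2),
$$[u,j(u)]=-u_x\qquad(u\in\mathcal H),\tag{2.10}$$
tested against compactly supported elements of $\mathcal A$.

A weak solution is locally Lipschitz in time with values in $H^{-2}_{\rm loc}$, after modification on a null set of times. By Rellich's theorem and lower semicontinuity, $u(t)\in\mathcal H$ for every $t$, with a locally uniform bound, and $u(t')\rightharpoonup u(t)$ as $t'\to t$. Mollifying the test function shows that
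$$\int\phi\,(u(t')-u(t))\,dx=-\int_t^{t'}\!\!\int\phi_x\,j\,dx\,d\sigma\tag{2.11}$$
whenever $\phi$ has compact support and $\phi_x\in\mathcal A$.

## 3. The Lax pair of a weak solution

Let $u$ be a weak solution on a compact interval $J$. For $\lambda\in\mathbb C$, put $V=-\lambda^2u+\lambda j$. Let $T(x,y;t)$ be the transfer matrix, defined by $\partial_xT=\lambda u(x,t)T$ and $T(y,y;t)=\mathbf 1$.

**Lemma 4.** There is a unique continuous $\Phi:\mathbb R\times J\to GL_N(\mathbb C)$ with
$$\Phi_x=\lambda u\Phi,\qquad \Phi_t=V\Phi,\qquad \Phi(0,0)=\mathbf 1.$$
For each $(x,t)$ it is entire in $\lambda$.

*Proof.* Restrict $\lambda$ to a disc. Choose a smooth probability density $\chi$ supported so near $0$ that $\|T(y,0;t)-\mathbf 1\|\le1/2$ on its support. Define
$$B(x,t)=T(x,0;t)\Big(\int\chi(y)T(y,0;t)\,dy\Big)^{-1}.$$
Then $B$ is continuous, is holomorphic in $\lambda$, and satisfies $B_x=\lambda uB$ and $\int\chi B=\mathbf 1$. We claim that
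$$B_t=VB-B\Omega,\qquad \Omega(t)=\int\chi VB\,dx.\tag{3.1}$$

Fix a scalar test function $f$ and a time $t$. Put $c=\int fB(t)$ and $F=f\mathbf 1-\chi c$. Since $\int FB(t)=0$, the function
$$h(x)=-\Big(\int_{-\infty}^xFB(t)\,dy\Big)B(x,t)^{-1}$$
has compact support. It satisfies $F=-h_x-\lambda hu(t)$, so $h_x\in\mathcal A$. For any $t'$, integration by parts and (2.11) give
$$\begin{aligned}\int f\,(B(t')-B(t))&=\int FB(t')=\lambda\int h\,(u(t')-u(t))B(t')\\&=-\lambda\int_t^{t'}\!\!\int\big(h_x\,j(\sigma)B(t')+h\,j(\sigma)B_x(t')\big)dx\,d\sigma.\end{aligned}$$
The factors $h,h_x,B,B_x$ are uniformly bounded in $\mathcal A$. Hence $t\mapsto\int fB$ is Lipschitz.

Now let $t$ be a Lebesgue point of $u:J\to H^{1/2}_{\rm loc}$. Divide by $t'-t$ and let $t'\to t$. The Lebesgue property lets us replace $u_x(\sigma)$ by $u_x(t)$, and the other factors converge in the sense $\rightharpoonup$. We obtain
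$$\frac d{dt}\int fB=-\lambda\int(h_xjB+hjB_x)=\lambda\int FjB+\lambda^2\int h[u,j]B.$$
By (2.10),
$$\int h[u,j]B=-\int hu_xB=\int(h_xuB+huB_x)=-\int FuB.$$
The derivative is therefore $\int FVB=\int fVB-c\,\Omega$. This proves (3.1).

The matrix $\Omega$ is bounded and measurable in $t$, and holomorphic in $\lambda$. Solve $Y'=\Omega Y$ with $Y(0)=B(0,0)^{-1}$, and set $\Phi=BY$.

Conversely, any solution $\Phi$ equals $BY$ with $Y=\int\chi\Phi$, and this $Y$ solves the same initial value problem. So $\Phi$ is unique. In particular it does not depend on the disc, and is entire. ∎

For a nonvanishing vector function $\psi$, we always write
$$n=\psi\psi^*/|\psi|^2.$$
Let $\psi=\Phi e$ with $0\ne e\in\mathbb C^N$. Then $\psi\in L^\infty_tH^1_{\rm loc}$ and $\psi_t\in L^\infty_tH^{-1}_{\rm loc}$. Mollification in $x$ justifies the chain rule in this class. So for real test functions $\chi$,
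$$\frac d{dt}\int\chi\log|\psi|\,dx=\operatorname{Re}\int\chi\operatorname{tr}(Vn)\,dx.\tag{3.2}$$

**Lemma 5.** Let $W(x,t)=\Phi(x,t)\Phi(x,0)^{-1}$.

1. $\|W^{\pm1}\|\le\exp\big(C_{u,J}(1+|\lambda|^2)\big)$ on $\mathbb R\times J$.
2. $W$ is unitary for real $\lambda$.
3. If $X=\mathbb R$ and $\lambda\in i\mathbb R$, then $\|W(x,t)^{\pm1}\|\to1$ as $|x|\to\infty$.

*Proof.* Use (3.2) with $\chi=\rho_{1/\varepsilon}(\cdot-x)$ and $0<\varepsilon\le1$. Both $\log|\psi|$ and $n$ are $C|\lambda|$-Lipschitz in space. Both $\operatorname{tr}(un)$ and $\int\chi\operatorname{tr}(jn)$ are purely imaginary. By (2.9), uniformly in $e$,
$$\Big|\log\frac{|\psi(x,t)|}{|\psi(x,0)|}\Big|\le C\varepsilon|\lambda|+m|t\operatorname{Im}(\lambda^2)|+C_{u,\varepsilon}|\operatorname{Im}\lambda|(1+|\lambda|)\int_J\|u(\sigma)\|_{\dot H^{1/2}(I_x)}d\sigma.$$
For 1, take $\varepsilon=1$. For 2, let $\varepsilon\to0$. For 3, let $|x|\to\infty$ using dominated convergence, and then let $\varepsilon\to0$. ∎

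## 4. A Hasimoto frame at each scale

In this section $u\in\mathcal H$ does not depend on time, and $\kappa=|\lambda|$. For $\mu\in\Sigma$, let $E_\mu(u)$ be the space of solutions of $\psi_x=\lambda u\psi$ on $\mathbb R$ such that
$$\sup_x e^{-\kappa|x|/4}\,|e^{-i\mu\lambda x}\psi(x)|<\infty.$$

**Lemma 6.** There is $\delta=\delta(M)>0$ with the following property. Suppose that $\kappa$ is admissible, $|\operatorname{Im}\lambda|\ge\kappa/2$, and $\beta=\beta(\kappa;u)\le\delta$.

1. Each $E_\mu$ is nonzero. Every solution is uniquely a sum $\psi=\sum\psi_\mu$ with $\psi_\mu\in E_\mu$, and $|\psi_\mu(x)|\le C|\psi(x)|$ for all $x$.
2. There is a function $d\ge0$ on $X$ with $\kappa\|d\|_2^2\le C\beta$ such that, for $0\ne\psi\in E_\mu$, for a.e. $x$, and for every matrix $Y$,
$$|\operatorname{tr}(un)-i\mu|\le d^2,\qquad |n_x|\le4\kappa d,\qquad |\operatorname{tr}([u,Y]n)|\le2|Y|d.\tag{4.1}$$

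*Proof.* Take $v,w,p$ as in Section 2.2. Define the parallel frame of $p$ by
$$g_x=[p,p_x]g,\qquad g(0)Ag(0)^{-1}=p(0),$$
with $g(0)$ unitary. Then $g$ is unitary. By (2.2), $(g^{-1}pg)_x=0$, so $p=gAg^{-1}$. The Hasimoto variable $q=g^{-1}g_x$ satisfies $|q|\le C|v_x|$.

Fix $a\in\mathbb R$ and $\mu\in\Sigma$. The function $z=e^{-i\mu\lambda(x-a)}g^{-1}\psi$ solves
$$z_x=\lambda(A-i\mu)z+Kz,\qquad K=-q+\lambda g^{-1}(u-p)g.\tag{4.2}$$
By (2.7), $|K|\le Cr$, where $r=|v_x|+\kappa|w|$. On the circle $g$ need not be periodic, but $r$ is.

Put $b=e^{-\kappa|\cdot|/4}*r$. By (2.6), $\|r\|_2^2\le C\kappa\beta$. The Cauchy–Schwarz and Young inequalities then give
$$\|b\|_\infty^2+\kappa\|b\|_2^2\le C\beta.\tag{4.3}$$

Membership of $\psi$ in $E_\mu$ means that $\|z\|_a=\sup_xe^{-\kappa|x-a|/4}|z(x)|$ is finite. For $\nu\ne\mu$, the operator $\partial_x-i(\nu-\mu)\lambda$ has a fundamental solution $k_\nu$ with $|k_\nu(x)|\le e^{-\kappa|x|/2}$. It has no nonzero homogeneous solution of finite norm. So for $\|z\|_a<\infty$, equation (4.2) is equivalent to
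$$z(x)=\zeta+\int_a^xP_\mu Kz\,dy+\sum_{\nu\ne\mu}(k_\nu*P_\nu Kz)(x),\qquad \zeta=P_\mu z(a).$$

For $y$ between $a$ and $x$ we have $|y-a|-|x-a|=-|x-y|$. For all $y$ we have $|y-a|-|x-a|\le|x-y|$. Hence the integral terms are bounded by
$$Cb(x)\,e^{\kappa|x-a|/4}\|z\|_a.$$
By (4.3), they define an operator of norm at most $1/2$ if $\delta$ is small. Each $\zeta\in\operatorname{ran}P_\mu$ thus determines exactly one element of $E_\mu$, and
$$|z(a)-\zeta|\le Cb(a)|\zeta|.\tag{4.4}$$

For small $\delta$, the resulting linear map $\sum_\mu\zeta_\mu\mapsto\sum_\mu z_\mu(a)$ is within $1/2$ of the identity of $\mathbb C^N$. Since $a$ is arbitrary, this proves part 1.

Because $(A-i\mu)\zeta=0$, (4.4) and (2.7) give
$$|(u-i\mu)\psi|\le d\,|\psi|,\qquad d=C(b+|w|).$$
The bound on $\|d\|_2$ follows from (4.3) and (2.6).

It remains to check (4.1). The matrix $u-i\mu$ is skew-Hermitian with eigenvalues in $i\mathbb Z$, so $|\psi^*(u-i\mu)\psi|\le|(u-i\mu)\psi|^2$. This is the first inequality. The second follows from
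$$n_x=Ln+nL^*-2\operatorname{Re}\operatorname{tr}(Ln)\,n,\qquad L=\lambda(u-i\mu).$$
The third follows from $[u,Y]=[u-i\mu,Y]$ and skew-Hermiticity. ∎

## 5. The flow controls the oscillation at every scale

**Proposition 7.** Every weak solution satisfies, for all $t$ and all $\kappa>0$,
$$\beta(\kappa;u(t))\le C\exp\big(C\|u_0\|^2_{\dot H^{1/2}}\big)\,\beta(\kappa;u_0).$$

*Proof.* Take $\lambda=-i\kappa$ and $S=-iu$. Then $\psi_x=\kappa S\psi$, and $S$ is Hermitian with top eigenvalue $m$. At a fixed time, define for $a<b$
$$D(a,b)=m\kappa(b-a)-\log\|T(b,a)\|=\min_{\psi\ne0}\ \kappa\int_a^b\big(m-\operatorname{tr}(Sn)\big)dx.\tag{5.1}$$
The minimum is over solutions $\psi$. The function $D$ is nonnegative and superadditive on adjacent intervals. Set
$$\alpha(\kappa;u)=\lim_{R\to\infty}D(-R,R)\ \text{ on }\mathbb R,\qquad \alpha(\kappa;u)=\limsup_{R\to\infty}\frac\pi R D(-R,R)\ \text{ on }\mathbb T.$$

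*Step 1: $\alpha$ is conserved.* We have
$$T(R,-R;t)=W(R,t)\,T(R,-R;0)\,W(-R,t)^{-1}.$$
Apply Lemma 5(3) on the line and Lemma 5(1) on the circle.

*Step 2: $\alpha\le C\beta$ if $\kappa$ is admissible and $\beta\le\delta$.* Insert a nonzero $\psi\in E_m$ into (5.1). By (4.1), $\alpha\le\kappa\|d\|_2^2\le C\beta$.

*Step 3: $\beta\le C\alpha$, with no smallness assumption.* Let $I=[a,a+2/\kappa]$, let $D=D(a,a+2/\kappa)$, and let $\psi$ attain the minimum in (5.1). The top eigenvalue of $S$ is simple, with gap at least $1$. Therefore
$$m-\operatorname{tr}(Sn)\ge1-\operatorname{tr}(P(u)n)=\tfrac12|n-P(u)|^2,$$
and so $\kappa\int_I|n-P(u)|^2\le2D$.

Next, $n_x=\kappa\big(Sn+nS-2\operatorname{tr}(Sn)n\big)$, and the right side vanishes when $n=P(u)$. Thus $|n_x|\le C\kappa|n-P(u)|$. By Cauchy–Schwarz, $|n(x)-n(y)|^2\le CD$ on $I$. With (2.1), these two bounds give
$$\kappa^2\iint_{I\times I}|u(x)-u(y)|^2dx\,dy\le C\,D(a,a+2/\kappa).\tag{5.2}$$

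Cut $[-R,R]$ along a translate of the lattice $(2/\kappa)\mathbb Z$, use superadditivity, and average over the translates. Letting $R\to\infty$ gives
$$\alpha\ge\frac\kappa2\int_XD(a,a+2/\kappa)\,da.$$
A pair $x,x+h$ with $0<h<1/\kappa$ lies in $I$ for a set of $a$ of measure at least $1/\kappa$. So (5.2) yields $\beta\le C\alpha$.

*Step 4: conclusion.* Let $\kappa$ be admissible. If $\beta(\kappa;u_0)\le\delta$, Steps 1–3 give $\beta(\kappa;u(t))\le C\beta(\kappa;u_0)$.

Otherwise put $L=\exp(\|u_0\|^2_{\dot H^{1/2}}/\delta)$. By (2.3) with $s=1/2$, some $\kappa'\in[\kappa,L\kappa]$ has $\beta(\kappa';u_0)\le\delta$. Then (2.5) gives
$$\beta(\kappa;u(t))\le CL\,\beta(\kappa';u(t))\le CL\delta\le CL\,\beta(\kappa;u_0).$$
Finally, on $\mathbb T$ with $\kappa<1$, (2.4) gives $\beta(\kappa;\cdot)\simeq\kappa\,\beta(1;\cdot)$, which reduces this case to $\kappa=1$. ∎

## 6. Uniqueness

The next lemma determines the growth in time of each $E_\mu$, up to an error $o(|\lambda|)$.

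**Lemma 8.** Let $u$ be a weak solution on a compact interval $J$. Let $|\operatorname{Im}\lambda|\ge\kappa/2$, and let $\psi=\Phi e\ne0$ satisfy $\psi(\cdot,0)\in E_\mu(u_0)$. Then, as $\kappa=|\lambda|\to\infty$,
$$\log\frac{|\psi(a,t)|}{|\psi(a,0)|}=\mu t\operatorname{Im}(\lambda^2)+o(\kappa),$$
uniformly in $\psi$, $a\in\mathbb R$ and $t\in J$.

*Proof.* By Proposition 7,
$$\tau_*=\sup_{t\in J}\tau(\kappa;u(t))\to0\qquad(\kappa\to\infty).$$
So for large $\kappa$, Lemma 6 applies at every time. By Lemma 5(1), $W$ is bounded in $x$. Hence $\psi(\cdot,t)\in E_\mu(u(t))$, and (4.1) holds at every time with $\kappa\|d\|_2^2\le C\tau_*$.

Let $\chi=\rho(\cdot-a)$. We have $\partial_x\log|\psi|=\operatorname{Re}(i\mu\lambda)+O(\kappa d^2)$. Since $\rho$ is even,
$$\int\chi\log|\psi|\,dx=\log|\psi(a,t)|+O(\tau_*).\tag{6.1}$$

We now estimate the right side of (3.2). By (4.1), the first part of $V$ contributes
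$$-\operatorname{Re}\Big(\lambda^2\!\int\chi\operatorname{tr}(un)\Big)=\mu\operatorname{Im}(\lambda^2)+O(\kappa\tau_*).\tag{6.2}$$
For the second part, split $u=v+w$ at scale $1/\kappa$ and write
$$j=[u,v_x]+\partial_x[v,w]+[w,v_x]+[w,w_x].$$
By (4.1), the first three terms contribute to $\int\chi\operatorname{tr}(jn)$ at most
$$C\|v_x\|_2\|d\|_2,\qquad C\|w\|_2\big(1+\kappa\|d\|_2\big),\qquad C\|w\|_2\|v_x\|_2,$$
respectively. For the middle term we integrated by parts.

Each entry $\phi$ of $\chi n$ satisfies $|\phi(x)-\phi(y)|\le C\min(1,\kappa|x-y|)$. Since $\int\min(1,\kappa|h|)^2h^{-2}dh=4\kappa$, the Gagliardo formula gives
$$\|\phi w\|_{H^{1/2}}\le C\big(\|w\|_{\dot H^{1/2}}+\kappa^{1/2}\|w\|_2\big).$$
By (2.8), the fourth term contributes at most $C\|w\|_{\dot H^{1/2}}$ times this quantity.

Using (2.6) in all four bounds, we get
$$\Big|\lambda\int\chi\operatorname{tr}(jn)\Big|\le C\kappa\big(\tau_*+\kappa^{-1/2}\tau_*^{1/2}\big)=o(\kappa).\tag{6.3}$$
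Integrate (3.2) in time and use (6.1)–(6.3). ∎

*Proof of Theorem 1(b).* Let $u_1,u_2$ be weak solutions on a compact interval with the same datum. Their fundamental solutions $\Phi_1,\Phi_2$ agree at $t=0$. Fix $(a,t)$ and consider the entire function
$$Z(\lambda)=\Phi_1(a,t)\Phi_2(a,t)^{-1}=W_1(a,t)W_2(a,t)^{-1}.$$
By Lemma 5, $Z$ has order at most $2$ and is unitary on $\mathbb R$. Also $Z(0)=\mathbf 1$.

Let $\lambda$ be large with $|\operatorname{Im}\lambda|\ge\kappa/2$. Given $e\in\mathbb C^N$, write $e=\sum e_\mu$ with $\Phi_1(\cdot,0)e_\mu\in E_\mu(u_0)$. The main term in Lemma 8 is the same for both solutions. Moreover $\Phi_2(\cdot,t)e_\mu\in E_\mu(u_2(t))$. So Lemma 8 and Lemma 6(1) give, at $(a,t)$,
$$|\Phi_1e|\le\sum_\mu|\Phi_1e_\mu|\le \exp(o(\kappa))\sum_\mu|\Phi_2e_\mu|\le C\exp(o(\kappa))\,|\Phi_2e|.$$
Thus $\|Z(\lambda)\|\le\exp(o(|\lambda|))$ on the rays $\arg\lambda=\pm\pi/3,\ \pm2\pi/3$.

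For $\varepsilon>0$, the function $e^{i\varepsilon\lambda}Z(\lambda)$ is therefore bounded on the rays $\arg\lambda=0,\pi/3,2\pi/3,\pi$. The sectors between these rays have opening $\pi/3<\pi/2$. By Phragmén–Lindelöf, the function is bounded in each sector, hence in the upper half-plane. It is then bounded there by its supremum on $\mathbb R$, which is $1$.

Letting $\varepsilon\to0$ gives $\|Z\|\le1$ in the upper half-plane. The same argument with $e^{-i\varepsilon\lambda}$ applies in the lower half-plane. By Liouville's theorem, $Z\equiv\mathbf 1$. Hence $\Phi_1=\Phi_2$, and the equation $\Phi_x=\lambda u\Phi$ gives $u_1=u_2$. ∎

## 7. Existence and continuity

### 7.1. Finite-energy data

Let $u_0\in\mathcal H$ with $u_0'\in L^2(X)$. We recall the lattice construction of [SSB]. Take a mesh $\varepsilon$ with $2\pi/\varepsilon\in\mathbb N$, and solve
$$\dot u_\ell=\varepsilon^{-2}[u_\ell,\,u_{\ell+1}-2u_\ell+u_{\ell-1}],\qquad u_\ell(0)=u_0(\varepsilon\ell).$$
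This is a locally Lipschitz ODE for square-summable perturbations of the datum. It keeps each $u_\ell$ on the orbit $M$ and conserves $\sum|u_{\ell+1}-u_\ell|^2$. Its solution is therefore global.

The piecewise linear interpolants satisfy $\|u^\varepsilon_x(t)\|_2\le\|u_0'\|_2$. For test functions $\phi$,
$$\frac d{dt}\,\varepsilon\sum_\ell\phi(\varepsilon\ell)u_\ell=-\int\phi'\,[u^\varepsilon,u^\varepsilon_x]\,dx.$$
So the interpolants are uniformly Hölder in space, and their local averages are uniformly Lipschitz in time. A subsequence converges locally uniformly, with $u_x^\varepsilon$ converging weakly. The limit is an $M$-valued distributional solution with
$$\|u_x(t)\|_2\le\|u_0'\|_2.\tag{7.1}$$

Locally in time, $u(t)-u_0=\partial_x\int_0^tj$ is bounded in $H^{-1}(X)$ and its derivative is bounded in $L^2$. It is therefore bounded in $H^1(X)$, and $u$ is a weak solution in our sense.

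### 7.2. Compactness

**Lemma 9.** Let $u_k$ be weak solutions on a compact interval $J$, with $u_k(0)\to u_0$ in $\mathcal H$. Then $u_k\in C(J;\mathcal H)$, and a subsequence converges in $C(J;\mathcal H)$ to a weak solution with datum $u_0$.

*Proof.* Here constants may depend on $J$ and on the sequence. By Proposition 7, the maps $u_k(t)$ are bounded in $\dot H^{1/2}$, and
$$\lim_{\kappa\to\infty}\ \sup_{k,t}\tau(\kappa;u_k(t))=0.\tag{7.2}$$
Put $v_k=\rho*u_k(0)$ and $f_k(t)=u_k(t)-v_k$. Then $v_k$ converges in $\dot H^{1/2}\cap L^2_{\rm loc}$, $v_k'$ converges in $H^1(X)$, and $f_k(0)$ converges in $L^2(X)$.

The norm $|p|$ is constant on $M$. So for a smooth cutoff $\theta$, (2.11) gives
$$\int\theta|f_k(t)|^2=\int\theta|f_k(0)|^2+2\int_0^t\!\!\int\big\langle j(u_k),(\theta v_k)_x\big\rangle\,dx\,d\sigma.\tag{7.3}$$
The last term is at most $C\|(\theta v_k)_x\|_{H^1}$. Taking $\theta=1$ on $\mathbb T$, or expanding cutoffs on $\mathbb R$, shows that $f_k(t)$ is bounded in $L^2(X)$.

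On $\mathbb R$, let $\theta_0$ be a standard cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Take $\theta=\theta_0(\cdot/R')-\theta_0(\cdot/R)$ and let $R'\to\infty$. For $R\ge1$ this gives
$$\int_{|x|>2R}|f_k(t)|^2\le\int_{|x|>R}|f_k(0)|^2+C\big(R^{-1/2}+\|v_k'\|_{H^1(|x|>R)}\big).$$
The right side tends to $0$ as $R\to\infty$, uniformly in $k$.

Thus the set $\{f_k(t)\}$ is bounded in $H^{1/2}(X)$ and has uniformly small spatial tails in $L^2$. By (7.2) and the convergence of $v_k$, it has uniformly small frequency tails in $H^{1/2}$. It is therefore relatively compact in $H^{1/2}(X)$.

The maps $t\mapsto f_k(t)$ are uniformly Lipschitz into $H^{-2}(X)$. On a compact subset of $H^{1/2}$ the two metrics are uniformly equivalent, so these maps are equicontinuous into $H^{1/2}$. The Arzelà–Ascoli theorem gives a convergent subsequence. The limit solves (1.1), by the continuity of $j$ noted in Section 2.3. ∎

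### 7.3. Proofs of Theorem 1 and Corollary 3

Approximate $u_0$ by finite-energy data as in Section 2.2. Section 7.1 and Lemma 9 give a continuous solution on every compact interval, and these solutions agree by (b). This proves (a). Lemma 9 and (b) also give (c).

The inequality in (d) follows from Proposition 7 and (2.3). If $u_0'\in L^2$, then $u$ is the solution of Section 7.1, so (7.1) holds. Solving from time $t$ back to time $0$ and using uniqueness gives the reverse inequality. Conservation of $\|u-Q\|_2$ follows from (7.3) with $v_k$ replaced by $Q$, letting $\theta\to1$.

For (e), let $u_k(0)\to u_0$ in $H^s_Q$ and $t_k\to t$. By (c), $u_k(t_k)\to u(t)$ in $\mathcal H$. By (d), the functions $u_k(t_k)-Q$ converge weakly in $L^2$ and their norms converge to the norm of the limit. So they converge strongly. If $s=1$, the same argument applies to the derivatives.

If $s<1$, Proposition 7 shows that $\int_R^\infty\kappa^{2s-2}\beta(\kappa;u_k(t_k))\,d\kappa\to0$ as $R\to\infty$, uniformly in $k$. By (2.4), this controls the frequency tails in $H^s$, so the convergence holds in $H^s$. Theorem 1 is proved.

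For Corollary 3, the tangent $\gamma_x$ must be the solution $u$ of Theorem 1. This forces $\gamma(t)=\gamma_0+\int_0^tj(u)\,d\sigma$. Conversely, this distribution has $x$-derivative $u(t)$, and its local averages are locally Lipschitz in $t$. It is therefore a continuous solution. If $\gamma_0$ is periodic, then so is $j(u)$, and hence so is $\gamma(t)$. ∎

## 8. Sharpness: proof of Theorem 2

**The circle.** Let $u^*=(\cos x,\sin x,0)$, a stationary solution. By [JS, Theorem 2], for every $c\in\mathbb R$ there are smooth solutions with $u_k(t)\to u^*(\cdot+ct)$ weakly in $H^{1/2}$ for every $t$. This convergence is strong in $H^s$ for $s<1/2$. Choosing $ct\notin2\pi\mathbb Z$ proves the claim.

**The line.** Here the matrix model is $p\mapsto p\times\cdot$, and we take $Q=e_3$.

*A symmetry.* Let $u$ be the solution with datum in $H^1_Q$, and take $\lambda=1$. Then $\Phi$ takes values in $SO(3)$. Put $U=\Phi^{-1}u\Phi$; in vector notation, $U=\Phi^{-1}u$. Both $u$ and $\Phi$ lie in $L^\infty_tH^1_{\rm loc}$ with time derivatives in $L^\infty_tH^{-1}_{\rm loc}$, so the product rule applies. With (2.10), it gives
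$$U_x=\Phi^{-1}u_x\Phi,\qquad \partial_xj(U)=\Phi^{-1}(j_x+u_x)\Phi,\qquad U_t=\Phi^{-1}(j_x-u_x)\Phi.$$
Hence $\tilde u(x,t)=U(x+2t,t)$ is a finite-energy solution of (1.1). If $\tilde u(0)\in H^1_Q$, then $\tilde u$ is the solution given by Theorem 1, by the end of Section 7.1 and uniqueness.

*The data.* Let $u_*=-Q$ on $[0,1]$ and $u_*=Q$ elsewhere. Then $u_*\in H^s_Q$. Let $O_\varphi$ be the rotation by $\varphi$ about $Q$, and put
$$c(x)=e_3\cos(\pi x/\varepsilon)+e_1\sin(\pi x/\varepsilon).$$
Define $u_0^\varepsilon\in H^1_Q$ to equal $c$ on $[0,\varepsilon]$, $-Q$ on $[\varepsilon,1]$, $O_\varphi c(1+\varepsilon-x)$ on $[1,1+\varepsilon]$, and $Q$ elsewhere.

Let $T_1,T_2,T_3$ be the transfer matrices of the three pieces, and let $O'$ be the half-turn about $e_2$. The path $-c(\varepsilon-x)$ has transfer matrix $T_1^{-1}$, and $O'c=-c$. Therefore
$$T_3=O_\varphi O'T_1^{-1}O'O_\varphi^{-1},\qquad T_3^{-1}Q=-O_\varphi O'T_1Q.$$
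Since $T_2$ is a rotation about $Q$, the unit vectors $-O'T_1Q$ and $T_2T_1Q$ have the same third component. We can thus choose $\varphi=\varphi(\varepsilon)$ so that $T_3T_2T_1Q=Q$. Then $\tilde u^\varepsilon(0)=Q$ outside $[0,1+\varepsilon]$, so $\tilde u^\varepsilon(0)\in H^1_Q$.

As $\varepsilon\to0$, we have $u_0^\varepsilon\to u_*$ in $L^2$. The transfer matrices of $u_*$ are rotations about $Q$, so also $\tilde u^\varepsilon(0)\to u_*$ in $L^2$. Both families have bounded total variation. Each difference $f$ from $u_*$ therefore satisfies $\omega_f(h)^2\le C\min(h,\|f\|_2^2)$. Hence both families converge to $u_*$ in $H^s$.

*The contradiction.* Suppose that a continuous extension exists, and let $y\in H^0_Q$ be its value at $u_*$. Then $u^\varepsilon(t)$, $\tilde u^\varepsilon(t)$ and $O_\vartheta u^\varepsilon(t)$ all converge to $y$ in $L^2$, for every $\vartheta$. So $O_\vartheta y=y$, and $y$ takes only the values $\pm Q$.

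The transfer matrices of $u^\varepsilon(t)$ therefore converge locally uniformly to rotations about $Q$. Along a subsequence, $\Phi^\varepsilon(0,t)\to O\in SO(3)$. Passing to the limit in the definition of $\tilde u^\varepsilon$ gives
$$y(x)=O^{-1}y(x+2t).$$
Since $y-Q\in L^2(\mathbb R)$, we must have $OQ=Q$. Then $y$ is periodic, so $y\equiv Q$. But Theorem 1(d) gives $\|y-Q\|_2=\|u_*-Q\|_2>0$, a contradiction. ∎
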